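\documentclass[reqno]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\pr}{\mathbf P}
\newcommand{\e}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Random walks on the Heisenberg group]{Green function asymptotics and the Martin boundary
for random walks on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finitely supported random walks on the discrete Heisenberg group which have a drift or
are killed at a constant rate. We find the exact asymptotics of the Green function in all directions
and determine the Martin compactification. The boundary consists of a circle of minimal points and
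a copy of $\Z^2$ formed by non-minimal points. We also show that, for such walks on a general
nilpotent group, all boundary points are minimal if and only if the commutator subgroup is finite.
\end{abstract}
\maketitle

\section{Introduction and statement of results}
Let $\{(X_j,Y_j);\,j\ge1\}$ be independent, identically distributed elements of the discrete
Heisenberg group
$$
\Gamma:=\{(x,z)\in\Z^2\times\R:\ z+x_1x_2/2\in\Z\},
$$
with the multiplication
$$
(x,z)(x',z'):=\left(x+x',\,z+z'+\tfrac12\,x\wedge x'\right),\qquad x\wedge x':=x_1x_2'-x_2x_1'.
$$
The product of the first $n$ of these elements equals $(S_n,A_n)$, where
$$
S_n:=\sum_{j=1}^nX_j\quad\text{and}\quad A_n:=\sum_{j=1}^nY_j+\frac12\sum_{j=1}^nS_{j-1}\wedge X_j.
$$
The last term is the signed area between the planar path $S_0,\ldots,S_n$ and its chord.
We always assume that the law of $(X_1,Y_1)$ has a finite support which generates $\Gamma$ as a
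semigroup. Fix $r>0$ and define the Green function and the Martin kernel by
$$
G(g):=\sum_{n=0}^\infty r^n\pr((S_n,A_n)=g)\quad\text{and}\quad K(h,g):=\frac{G(h^{-1}g)}{G(g)}.
$$
The Martin boundary is the set of all limits of the functions $K(\cdot,g)$ as $g\to\infty$, with the
topology of pointwise convergence. We are interested in the behaviour of $G$ at infinity and in
this boundary. Put
$$
\varphi(u):=r\e e^{\ip{u}{X_1}}\quad\text{and}\quad D:=\{u\in\R^2:\varphi(u)\le1\}.
$$
We shall work under the condition
\begin{equation}
\label{cond}
\min_u\varphi(u)<1.
\end{equation}
It holds for every walk if $r<1$, and for $r=1$ it means that $\e X_1\ne0$. Under \eqref{cond}, $D$ is
a compact convex set whose boundary is analytic and has positive curvature.

For walks on $\Z^d$ the problem was solved in 1966 by Ney and Spitzer \cite{NS66}. They found the
asymptotics of the Green function and deduced that the Martin boundary is the sphere of exponential
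functions $e^{\ip{u}{\cdot}}$, $u\in\partial D$. In the same year Margulis \cite{Margulis66} proved
that every positive harmonic function on a nilpotent group is a mixture of such exponentials.
(See Benoist \cite{Benoist21} for what happens on $\Gamma$ without the semigroup assumption.)
This identifies the minimal part of the boundary, and it shows that the boundary is a single point
when $\min\varphi=1$. It does not tell us which mixtures are limits of Martin kernels, or along which
sequences these limits are attained. As far as we know, under \eqref{cond} the Martin compactification
has not been determined for any finitely generated nilpotent group which is not virtually abelian.
The description of Martin boundaries of relatively hyperbolic groups by Dussaule, Gekhtman, Gerasimov
and Potyagailo \cite{DGGP20} is likewise confined to virtually abelian parabolic subgroups.

The closest earlier result concerns Brownian motion on the real Heisenberg group, killed at a constant
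rate. Its Green function has an explicit integral representation, from which Hueber and M\"uller
\cite{HM89} derived asymptotics and showed that the Martin boundary is a closed disc. No such formula
is available for random walks. The local limit theorems of Alexopoulos \cite{Alex02}, Breuillard
\cite{Breuillard05} and B\'enard and Breuillard \cite{BB23} do not reach the large deviations which
govern $G$, and the large deviation principle of Baldi and Caramellino \cite{BC99} works on the
logarithmic scale, which is too rough for the ratio $K$.

A related area problem is treated in the paper \cite{PW18} by Perfilev and Wachtel. They proved that, for a
one-dimensional walk with negative drift and light tails, the area of an excursion equals $a$ with
probability asymptotic to $c_1a^{-3/4}e^{-c_2\sqrt a}$. Their idea is to give every increment its own
exponential tilt, determined by the weight of this increment in the area, and then to optimise over
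the duration of the path. For the signed area of a planar path the same rule makes the tilting
parameter travel along the curve $\partial D$. We now describe the paths which govern $G$.

Let $J$ be the rotation by $\pi/2$, so that $x\wedge y=\ip{Jx}{y}$. We parametrise $\partial D$,
counterclockwise, by a solution of
$$
\gamma'(t)=J\nabla\varphi(\gamma(t)),
$$
and denote the period of $\gamma$ by $T$. For $t\in\R/T\Z$, $\beta\in\R$ and real $n>0$ set
\begin{equation}
\label{path}
\begin{split}
x(t,\beta,n)&:=\int_0^n\nabla\varphi(\gamma(t+\beta\sigma))\,d\sigma,\\
z(t,\beta,n)&:=\frac12\int_0^nx(t,\beta,\sigma)\wedge\nabla\varphi(\gamma(t+\beta\sigma))\,d\sigma.
\end{split}
\end{equation}
By Lemma~\ref{lem:coord} below, every point $(x,z)$ with $x\ne0$ has exactly one representation
\eqref{path} with $|\beta|n<T$. We therefore regard $t$, $\beta$ and $n$ as functions of $(x,z)$.
Let $\Delta$ be the absolute value of the Jacobian $\partial(x,z)/\partial(t,\beta,n)$; a closed
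formula is given in \eqref{jac}. Define
$$
I(x,z):=\ip{\gamma(t)}{x}+2\beta z,\qquad
B(x,z):=\frac{1}{2\pi\sqrt\Delta}\exp\left\{\int_t^{t+\beta n}\eta(\sigma)\,d\sigma\right\},
$$
where $\eta(\sigma):=r\e[Y_1e^{\ip{\gamma(\sigma)}{X_1}}]$. Finally, let $|D|$ be the area of $D$ and
$$
H(y):=\int_0^Te^{\ip{\gamma(\sigma)}{y}}d\sigma.
$$

\begin{theorem}
\label{T1}
Assume that \eqref{cond} holds. Then, for $(x,z)\in\Gamma$ and uniformly in $z$,
\begin{equation}
\label{T1.1}
G(x,z)\sim B(x,z)e^{-I(x,z)},\quad |x|\to\infty.
\end{equation}
Furthermore, for every fixed $x\in\Z^2$,
\begin{equation}
\label{T1.2}
G(x,z)\sim\varkappa_\pm H(-x)|z|^{-3/4}e^{-\theta\sqrt{|z|}},\quad z\to\pm\infty,
\end{equation}
where
$$
\theta:=2\sqrt{|D|}\quad\text{and}\quad
\varkappa_\pm:=\frac{|D|^{1/4}}{4\pi^{3/2}}\exp\left\{\pm\int_0^T\eta(\sigma)\,d\sigma\right\}.
$$
\end{theorem}

Every sequence tending to infinity in $\Gamma$ has a subsequence covered by \eqref{T1.1} or by
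\eqref{T1.2}. This leads to a complete description of the Martin compactification.

\begin{theorem}
\label{T2}
Assume that \eqref{cond} holds and fix $h=(y,\zeta)\in\Gamma$. Then, uniformly in $z$,
\begin{equation}
\label{T2.1}
K(h,(x,z))-e^{\ip{\gamma(t)}{y}}\to0,\quad|x|\to\infty,
\end{equation}
where $t=t(x,z)$. For every fixed $x$,
\begin{equation}
\label{T2.2}
K(h,(x,z))\to K_x(h):=\frac{H(y-x)}{H(-x)},\quad|z|\to\infty.
\end{equation}
The Martin boundary consists of the minimal functions $e^{\ip{u}{y}}$, $u\in\partial D$, and the
non-minimal functions $K_x$, $x\in\Z^2$. All these functions are distinct, and the boundary is
homeomorphic to $\Z^2$ compactified by the circle of directions.
\end{theorem}

Non-minimal points are not a peculiarity of $\Gamma$. Let $\Lambda$ be an infinite, finitely generated
nilpotent group, and let $g\mapsto\bar g\in\Z^d$ be the projection onto its abelianisation modulo
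torsion. For a walk on $\Lambda$ we define $G$, $K$ and $\varphi$ as above, with $X_1$ the projection
of the first increment.

\begin{theorem}
\label{T3}
Consider a walk whose increments have a finite support generating $\Lambda$ as a semigroup, and assume
that \eqref{cond} holds. Then all points of the Martin boundary are minimal if and only if
$[\Lambda,\Lambda]$ is finite.
\end{theorem}

We are not able to describe the whole boundary in this generality, or even for Heisenberg groups of
higher dimension: the proof of Lemma~\ref{lem:coord} uses the geometry of planar convex sets.

In \cite{PW18} the area is a linear function of the increments, and the change of measure is followed
by a local limit theorem. Our area is quadratic, and for $x=0$ there is a whole circle of optimal
paths. Our tilt depends on the current position instead of the time. We construct
a function $F$ which solves the equation for $G$ up to a small error and use it to change the measure.
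An entropy inequality then shows that the accumulated error is under control.

Several ingredients come from elsewhere. The curves \eqref{path} are the solutions of the isoperimetric
problem of Busemann \cite{Busemann47}; their role as geodesics of the Heisenberg group is due to
Berestovskii \cite{Ber94}. The functions in Section~\ref{sec:approx} are real versions of the WKB
approximation and of its integral form near a caustic, see Duistermaat \cite{Duistermaat74}.
Correcting an almost harmonic function is a device used by Denisov and Wachtel \cite{DW15}, and guessed
asymptotics for a linear recursion are verified by means of a random walk in Elvey Price, Fang, Louf
and Wallner \cite{EFLW25}. Sharp asymptotics for self-avoiding polygons of fixed area, a problem related
to \eqref{T1.2}, were obtained by a different method by Hryniv and Ioffe \cite{HI04}.

\section{Exponential change of measure along the curve $\partial D$}
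\label{sec:tilt}
Write $s=(y,\zeta)$ for a possible increment and put $\mu(s):=r\pr((X_1,Y_1)=s)$. Then
$G=\sum_{n\ge0}\mu^{*n}$, where
$$
(f_1*f_2)(g):=\sum_hf_1(h)f_2(h^{-1}g)=\sum_sf_1(gs^{-1})f_2(s).
$$
For every $u\in\partial D$,
\begin{equation}
\label{tilt}
\mu_u(s):=e^{\ip{u}{y}}\mu(s)
\end{equation}
is a probability measure, under which $y$ has mean $\nabla\varphi(u)$.

Let us first give an informal interpretation of \eqref{path}. The gradient of $A_n$ with respect to
$X_j$ is $J(S_j-S_n/2)+O(1)$. Hence an exponential tilt of $(S_n,A_n)$ with parameters $(v,\beta)$ acts on
the $j$th increment with the parameter $u_j\approx v+\beta J(S_j-S_n/2)$. On average,
$u_{j+1}-u_j\approx\beta J\nabla\log\varphi(u_j)$, so that $u_j$ follows a level curve of $\varphi$.
Optimisation over $n$ selects the level one. Thus $u_j\approx\gamma(t+\beta j)$, and \eqref{path} is the
typical path of the walk whose $j$th increment has the law $\mu_{u_j}$. The proofs below use only the
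definition \eqref{path}.

If we multiply $\mu(s)$ by $e^{\ip{u_*}{y}}$, then $D$ is shifted by $-u_*$, and both sides of
\eqref{T1.1} and \eqref{T1.2} are multiplied by $e^{\ip{u_*}{x}}$. All terms in \eqref{T2.1} and
\eqref{T2.2} are multiplied by $e^{\ip{u_*}{y}}$. In proving Theorems \ref{T1} and \ref{T2} we may
therefore assume that
\begin{equation}
\label{mass}
\mu(\Gamma)=\varphi(0)<1.
\end{equation}

We view $\Gamma$ as a subgroup of $\R^2\times\R$ with the same multiplication, and denote the identity by
$o$. Put $\|g\|:=(|x|^4+z^2)^{1/4}$ for $g=(x,z)$. A function $f$ has \emph{degree} $\alpha$ if
$f(\lambda x,\lambda^2z)=\lambda^\alpha f(x,z)$ for all $\lambda>0$. A \emph{cone} is a subset of
$\R^3\setminus\{o\}$ which is invariant under these dilations. The dilations act on the parameters in
\eqref{path} by $(t,\beta,n)\mapsto(t,\beta/\lambda,\lambda n)$. Hence $I$, $\beta$ and $B$ have degrees
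$1$, $-1$ and $-2$. The letters $c$ and $C$ stand for positive constants depending on $\mu$ only.

\subsection{Geometry of the tilted paths}
Set $t_1:=t+\beta n$. We write $\gamma_0,\gamma_0'$ for the values of $\gamma,\gamma'$ at $t$ and
$\gamma_1,\gamma_1'$ for their values at $t_1$. Define
$$
w:=\gamma_1-\gamma_0,\qquad
\Sigma:=\frac12\int_t^{t_1}(\gamma(\sigma)-\gamma_0)\wedge\gamma'(\sigma)\,d\sigma.
$$
Thus $w$ is a chord of $D$, and $\Sigma$ is the area between the arc and the chord, taken with the sign
of $\beta$. Since $\gamma'=J\nabla\varphi(\gamma)$, the definition \eqref{path} gives
\begin{equation}
\label{chord}
\beta Jx=w\quad\text{and}\quad\beta^2z=\Sigma.
\end{equation}
Differentiating $\Sigma$ in $t$ and $t_1$, we get
\begin{equation}
\label{dSigma}
d\Sigma=\tfrac12\,w\wedge(d\gamma_0+d\gamma_1).
\end{equation}
We shall also use the notation
$$
m=m(t):=\nabla\varphi(\gamma(t)),\qquad
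k=k(t):=\gamma'(t)\wedge\gamma''(t)=\ip{Jm}{\varphi''(\gamma(t))Jm}>0.
$$

\begin{lemma}
\label{lem:coord}
The map \eqref{path} is an analytic diffeomorphism of $\{n>0,\ |\beta|n<T\}$ onto $\{x\ne0\}$, and
$\beta$ has the sign of $z$. If $z\ne0$ then
\begin{equation}
\label{jac}
\Delta=\beta^{-4}N,\qquad
N:=(\gamma_0'\wedge w)(w\wedge\gamma_1')-2\Sigma\,(\gamma_0'\wedge\gamma_1').
\end{equation}
If $z=0$ then
\begin{equation}
\label{jac0}
x=nm,\qquad\Delta=\frac{k^2n^4}{12},\qquad\partial_z\beta=\frac{12}{kn^3}.
\end{equation}
\end{lemma}

\begin{proof}
The map is analytic. By \eqref{path} and \eqref{chord}, $x\ne0$ and $z$ has the sign of $\beta$.
If $z=0$ then $x=nm(t)$, and this determines $t$ and $n$ uniquely.

Now fix $x\ne0$ and $z>0$. By \eqref{chord}, the preimages of $(x,z)$ correspond to those chords $w$ which
are positive multiples of $Jx$ and satisfy $\Sigma/|w|^2=z/|x|^2$. Index the chords in this direction by
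their distance $\sigma$ from the tangent line with outer normal $x/|x|$, and let $b(\sigma)$ be their
length. The function $b$ is strictly concave and vanishes at both ends of its interval of definition,
and $\Sigma=\int_0^\sigma b$. We have
$$
\left(\Sigma/b^2\right)'=(b^2-2\Sigma b')/b^3>0.
$$
Indeed, this is clear if $b'\le0$. If $b'>0$ then the graph of $b$ lies below its tangent at $\sigma$,
whence $\Sigma<b^2/(2b')$. Since $b(\sigma)$ is of order $\sqrt\sigma$ for small $\sigma$, the ratio
$\Sigma/b^2$ increases from $0$ to $\infty$. So there is exactly one preimage. The case $z<0$ is the same,
with the arc traversed clockwise.

For $\beta\ne0$ we take $(t,t_1,\beta)$ as variables. By \eqref{chord} and \eqref{dSigma}, the three
partial derivatives of $(Jx,z)$ are
$$
\left(-\frac{\gamma_0'}{\beta},\frac{w\wedge\gamma_0'}{2\beta^2}\right),\quad
\left(\frac{\gamma_1'}{\beta},\frac{w\wedge\gamma_1'}{2\beta^2}\right),\quad
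\left(-\frac{w}{\beta^2},-\frac{2\Sigma}{\beta^3}\right).
$$
Their determinant is $-\beta^{-5}N$. As $\partial t_1/\partial n=\beta$, we obtain $\Delta=\beta^{-4}|N|$.

Let us show that $N>0$. Since $N$ is symmetric in $t$ and $t_1$, we may assume that $t<t_1<t+T$.
By strict convexity, $\gamma_0'\wedge w$ and $w\wedge\gamma_1'$ are positive. This settles the case
$\gamma_0'\wedge\gamma_1'\le0$. In the opposite case the arc turns by less than $\pi$, and it lies in
the triangle bounded by the chord and the two tangents. The area of this triangle equals
$(\gamma_0'\wedge w)(w\wedge\gamma_1')/(2\gamma_0'\wedge\gamma_1')$ and exceeds $\Sigma$. Hence $N>0$.

Finally, let $\alpha:=\beta n\to0$. By Taylor's formula,
$$
\gamma_0'\wedge w\sim w\wedge\gamma_1'\sim\frac{k\alpha^2}{2},\qquad
\gamma_0'\wedge\gamma_1'\sim k\alpha,\qquad\Sigma\sim\frac{k\alpha^3}{12}.
$$
Therefore $N\sim k^2\alpha^4/12$ and $z\sim\beta kn^3/12$, which gives \eqref{jac0}. The Jacobian thus
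vanishes nowhere, and the bijection is a diffeomorphism.
\end{proof}

Let $\X=(\X_1,\X_2):=\nabla_x+\frac12(Jx)\partial_z$. These vector fields are left-invariant and
divergence-free. They lower the degree by one, while $\partial_z$ lowers it by two.

\begin{lemma}
\label{lem:grad}
On $\{x\ne0\}$ we have $I>0$ and
\begin{equation}
\label{grad}
\nabla_xI=v:=\frac{\gamma_0+\gamma_1}{2},\qquad\partial_zI=\beta,\qquad\X I=\gamma_1.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{chord}, $\gamma(t+\beta\sigma)=\gamma_0+\beta Jx(t,\beta,\sigma)$. Together with the
convexity of $\varphi$ and \eqref{mass}, this yields
$$
I=\int_0^n\ip{\gamma(t+\beta\sigma)}{\nabla\varphi(\gamma(t+\beta\sigma))}\,d\sigma\ge n(1-\varphi(0))>0.
$$
By continuity, it suffices to prove \eqref{grad} for $\beta\ne0$. From \eqref{chord} and \eqref{dSigma},
$$
\beta^2dz+2\beta z\,d\beta=d\Sigma=\beta Jx\wedge dv=-\beta\ip{x}{dv}.
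$$
Since $w$ is orthogonal to $x$, we have $I=\ip{v}{x}+2\beta z$. Consequently,
$dI=\ip{v}{dx}+\beta\,dz$ and $\X I=v+\beta Jx/2=\gamma_1$.
\end{proof}

\subsection{Almost closed paths}
\label{subsec:axis}
We now look at a neighbourhood of the axis $\{x=0\}$. The map $(x_1,x_2,z)\mapsto(x_2,x_1,-z)$ is an
automorphism of $\Gamma$. It carries $I$, $B$ and $H$ to the corresponding functions for the image walk
and exchanges $\varkappa_+$ and $\varkappa_-$. For this reason we describe all constructions near the
axis for $z>0$ only, and transfer them to $z<0$ by this map.

Put $\omega=\omega(\vartheta):=(\cos\vartheta,\sin\vartheta)$ and use polar coordinates $x=\rho\omega$.

\begin{lemma}
\label{lem:axis}
There exists $\varepsilon_0>0$ such that $\gamma_0$, $\gamma_1$, $\beta$, $I$ and
$\widetilde B:=\sqrt\rho\,B$, as functions of $(\rho,\vartheta,z)$, extend analytically to
$\{|\rho|<\varepsilon_0\sqrt z\}$, with $\widetilde B>0$. At $\rho=0$ one has
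$\gamma_0=\gamma_1=\gamma(t)$, where
\begin{equation}
\label{axis.1}
\omega(\vartheta)=-\frac{m(t)}{|m(t)|},\qquad\frac{d\vartheta}{dt}=\frac{k}{|m|^2},
\end{equation}
and
\begin{equation}
\label{axis.2}
\beta=\sqrt{\frac{|D|}{z}},\qquad I=\theta\sqrt z,\qquad
\widetilde B=\frac1{2\pi}\left(\frac{|m|\beta^3}{2|D|k}\right)^{1/2}
\exp\left\{\int_0^T\eta(\sigma)\,d\sigma\right\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta>0$ and $\beta n=T-\delta$. Setting $m_\delta:=\int_0^1m(t-\sigma\delta)\,d\sigma$, we infer from
\eqref{chord} that $x=-\delta m_\delta/\beta$. Hence, for small $\delta>0$,
$$
\frac{\rho}{\sqrt z}=\frac{\delta|m_\delta|}{\sqrt\Sigma},\qquad
\omega(\vartheta)=-\frac{m_\delta}{|m_\delta|},\qquad\beta=\sqrt{\frac\Sigma z}.
$$
The right hand sides remain analytic for $\delta$ in a two-sided neighbourhood of zero, and
$\Sigma=|D|$ at $\delta=0$. On the circle $\delta=0$ we get \eqref{axis.1}, so that $t\mapsto\vartheta$
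is a diffeomorphism of circles. Moreover, $\rho/\sqrt z$ vanishes there and has a positive derivative in
$\delta$. By the inverse function theorem and compactness, $(\delta,t)$ is an analytic function of
$(\rho/\sqrt z,\vartheta)$ for small $|\rho|/\sqrt z$. This proves all the claims except those about
$\widetilde B$.

In \eqref{jac}, both $\gamma_0'\wedge w$ and $w\wedge\gamma_1'$ are $O(\delta^2)$, while
$\gamma_0'\wedge\gamma_1'=-k\delta+O(\delta^2)$. Therefore $N/\delta$ is analytic and equals $2|D|k$ at
$\delta=0$. It remains to note that $\Delta/\rho=(N/\delta)/(|m_\delta|\beta^3)$.
\end{proof}

In particular, $I$ extends continuously to the axis, with $I(0,z)=\theta\sqrt{|z|}$. Being positive
and of degree one, it satisfies
\begin{equation}
\label{I.norm}
c\|g\|\le I(g)\le C\|g\|.
\end{equation}

\section{An approximate Green function}
\label{sec:approx}
Away from $o$ the Green function solves $G*\mu=G$. In this section we construct a function $F$ which has
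the asymptotics stated in Theorem~\ref{T1} and satisfies
\begin{equation}
\label{approx}
(F*\mu)(g)=F(g)\left(1+O(\|g\|^{-2})\right),\quad\|g\|\to\infty.
\end{equation}
When we say that an asymptotic relation holds in an open cone, we mean that it holds uniformly on every
closed subcone, at all real points.

Let $\Phi$ be a smooth function of degree one on an open cone, and let $a$ be smooth, positive and of
some degree. Taylor's formula for $\sigma\mapsto\Phi(g\cdot(-\sigma y,-\sigma\zeta))$ gives
$$
\Phi(gs^{-1})=\Phi(g)-\ip{y}{\X}\Phi(g)-\zeta\partial_z\Phi(g)+\tfrac12\ip{y}{\X}^2\Phi(g)+O(\|g\|^{-2}).
$$
Similarly, $a(gs^{-1})/a(g)=1-\ip{y}{\X}\log a(g)+O(\|g\|^{-2})$. Summing over the support of $\mu$,
we obtain
\begin{equation}
\label{wkb}
(ae^{-\Phi})*\mu=ae^{-\Phi}\left(\varphi(\X\Phi)+R+O(\|g\|^{-2})\right),
\end{equation}
where
$$
R:=\sum_s\mu(s)e^{\ip{\X\Phi}{y}}
\left(\zeta\partial_z\Phi-\tfrac12\ip{y}{\X}^2\Phi-\ip{y}{\X}\log a\right)
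$$
has degree $-1$. If $\Phi$ and $a$ depend smoothly on an angle $\vartheta$, then \eqref{wkb} is uniform
in $\vartheta$.

\begin{proposition}
\label{prop:F0}
The function $F_0:=Be^{-I}$ satisfies \eqref{approx} in the cone $\{x\ne0\}$.
\end{proposition}

\begin{proof}
We apply \eqref{wkb} with $\Phi=I$ and $a=B$. By \eqref{grad}, $\varphi(\X I)=\varphi(\gamma_1)=1$.
Denoting the partial derivatives of $\varphi$ by subscripts, we also have
$$
R=\beta\eta(t_1)-\frac12\sum_{i,j}\varphi_{ij}(\gamma_1)\X_i\X_jI-\sum_i\varphi_i(\gamma_1)\X_i\log B.
$$
By \eqref{path}, the vector field $\sum_i\varphi_i(\X I)\X_i$ equals $\partial_n$ in the coordinates
$(t,\beta,n)$. Its divergence with respect to $dx\,dz$ is $\sum_{i,j}\varphi_{ij}(\gamma_1)\X_i\X_jI$.
Computed in the coordinates $(t,\beta,n)$, the same divergence is $\partial_n\log\Delta$. Hence
$$
R=\beta\eta(t+\beta n)-\partial_n\log\left(B\sqrt\Delta\right)=0
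$$
by the definition of $B$.
\end{proof}

We shall use the following consequence. Suppose that, in an open subcone of $\{x\ne0\}$, a function
has the form
\begin{equation}
\label{perturb}
F_0\left(1+\psi+O(\|g\|^{-2})\right)\quad\text{with }\psi\text{ smooth of degree }-1.
\end{equation}
Then it satisfies \eqref{approx} in this subcone, because $\psi(gs^{-1})=\psi(g)+O(\|g\|^{-2})$.

The function $F_0$ is infinite on the axis. Near the axis we replace it by a mixture over the circle of
closed paths. By Lemmas \ref{lem:grad} and \ref{lem:axis}, the function $M:=\ip{v}{J\omega}$ is analytic
in $(\rho,\vartheta,z)$ for $|\rho|<\varepsilon_0\sqrt z$, and
$$
I_\rho=\ip{v}{\omega},\qquad I_\vartheta=\rho M.
$$
Here subscripts denote partial derivatives in the variables $(\rho,\vartheta,z)$. We now treat
$\vartheta$ as a free variable. For $g=(x,z)$ put
$$
\rho:=\ip{x}{\omega(\vartheta)},\qquad\tau:=\ip{x}{J\omega(\vartheta)},\qquad
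\Phi(g,\vartheta):=I(\rho,\vartheta,z)+\tau M(\rho,\vartheta,z).
$$
Let $\partial_\vartheta$ denote the derivative at fixed $g$. Since $\partial_\vartheta\rho=\tau$ and
$\partial_\vartheta\tau=-\rho$,
\begin{equation}
\label{dPhi}
\partial_\vartheta\Phi=-\tau Q,\qquad Q:=-(I_\rho+M_\vartheta+\tau M_\rho).
\end{equation}
The function $Q$ has degree zero. At $x=0$ we get from \eqref{axis.1} that
\begin{equation}
\label{Q0}
Q=-\ip{v_\vartheta}{J\omega}=-\frac{dt}{d\vartheta}\ip{Jm}{J\omega}=\frac{|m|^3}{k}>0.
\end{equation}
Fix $\varepsilon<\varepsilon_0/4$ so small that $Q>0$ for all $\vartheta$ on the cone
$U:=\{z>0,\ |x|<4\varepsilon\sqrt z\}$, and define
$$
F_1(g):=\int_0^{2\pi}a(g,\vartheta)e^{-\Phi(g,\vartheta)}d\vartheta,\qquad
a:=\sqrt{\frac{Q}{2\pi}}\,\widetilde B(\rho,\vartheta,z),\qquad g\in U.
$$
The function $a$ is analytic, positive and of degree $-3/2$.

If $x\ne0$ and $\vartheta_0:=\arg x$, then \eqref{dPhi} can be written as
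\begin{equation}
\label{Phi.int}
\Phi(g,\vartheta)=I(g)+|x|\int_{\vartheta_0}^\vartheta\sin(\sigma-\vartheta_0)\,Q(g,\sigma)\,d\sigma.
\end{equation}
Thus $\Phi(g,\cdot)$ attains its minimum only at $\vartheta_0$. At this point
\begin{equation}
\label{saddle}
\partial_\vartheta^2\Phi=|x|Q>0\quad\text{and}\quad a\sqrt{2\pi/\partial_\vartheta^2\Phi}=B(g).
\end{equation}
We apply Laplace's method with the large parameter $\|g\|$ and keep the first correction term, which is a
smooth function of the derivatives of $a$ and $\Phi$ at $\vartheta_0$. This shows that $F_1$ has the form
\eqref{perturb} in $U\cap\{x\ne0\}$, and so it satisfies \eqref{approx} in that cone. The next
statement says that the estimate remains uniform up to the axis.

\begin{proposition}
\label{prop:F1}
The function $F_1$ satisfies \eqref{approx} in the whole cone $U$.
\end{proposition}

\begin{proof}
We begin with an observation. Let $p$ be an analytic function of degree $\alpha$ on
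$U\times(\R/2\pi\Z)$ which vanishes on $\{\tau=0,\ \rho>0\}$. The variables $(\rho,\tau,z,\vartheta)$ are
analytic coordinates, and the hypersurface $\{\tau=0\}$ is connected. Hence $p$ vanishes on all of this
hypersurface, and $p/\tau$ is analytic. By \eqref{dPhi}, $p=q\,\partial_\vartheta\Phi$ with an analytic
function $q$ of degree $\alpha-1$. Integration by parts gives
\begin{equation}
\label{parts}
\int_0^{2\pi}pe^{-\Phi}d\vartheta=\int_0^{2\pi}(\partial_\vartheta q)e^{-\Phi}d\vartheta.
\end{equation}
In other words, such a $p$ may be replaced under the integral by an analytic function of degree $\alpha-1$.

By \eqref{wkb}, in the cone $U$,
$$
F_1*\mu-F_1=\int_0^{2\pi}\left(\varphi(\X\Phi)-1+R\right)ae^{-\Phi}d\vartheta+O(\|g\|^{-2})F_1.
$$
The set $\{\tau=0,\ \rho>0\}$ is the set where $\vartheta=\arg x$. There we have $\Phi=I$ and
$\partial_\vartheta\Phi=0$. By the chain rule, $\X\Phi=\X I$, and hence $\varphi(\X\Phi)=1$.
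Applying \eqref{parts} to $(\varphi(\X\Phi)-1)a$, we arrive at
\begin{equation}
\label{F1.1}
F_1*\mu-F_1=\int_0^{2\pi}p_1e^{-\Phi}d\vartheta+O(\|g\|^{-2})F_1
\end{equation}
with an analytic function $p_1$ of degree $-5/2$.

Fix $g_0=(x,z)\in U$ with $x\ne0$, and let $g=(\lambda x,\lambda^2z)$ with $\lambda\to\infty$. By
Laplace's method, the integral in \eqref{F1.1} equals
$$
\left(\frac1\lambda\,\frac{p_1(g_0,\arg x)}{a(g_0,\arg x)}+O(\lambda^{-2})\right)F_1(g).
$$
On the other hand, we already know that the left hand side of \eqref{F1.1} is $O(\lambda^{-2})F_1(g)$ at
these points. Therefore $p_1(g_0,\arg x)=0$, and \eqref{parts} applies to $p_1$ as well. We may thus
replace $p_1$ in \eqref{F1.1} by an analytic function $p_2$ of degree $-7/2$. On every closed subcone of
$U$ we have $|p_2|=O(\|g\|^{-2})a$, uniformly in $\vartheta$. This completes the proof.
\end{proof}

We define $F_1$ near the negative half-axis by the symmetry of Subsection~\ref{subsec:axis}, taking the
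same $\varepsilon$ for both half-axes. Let $\chi$ be a smooth function of degree zero, with values in
$[0,1]$, which equals one for $|x|\le\varepsilon\sqrt{|z|}$ and zero for $|x|\ge2\varepsilon\sqrt{|z|}$. Set
$$
F:=\chi F_1+(1-\chi)F_0,\qquad F(o):=1.
$$

\begin{proposition}
\label{prop:F}
The function $F$ satisfies \eqref{approx} uniformly on $\Gamma$, and
\begin{equation}
\label{F.bounds}
e^{-C(1+\|g\|)}\le F(g)\le Ce^{-I(g)},\quad g\in\Gamma.
\end{equation}
The relations \eqref{T1.1} and \eqref{T1.2} hold with $F$ in place of $G$. Moreover, writing $x=nm(t)$,
we have
\begin{equation}
\label{F.sum}
\overline F(x):=\sum_{z:\,(x,z)\in\Gamma}F(x,z)\sim\frac{e^{-\ip{\gamma(t)}{x}}}{\sqrt{2\pi kn}},
\quad|x|\to\infty.
\end{equation}
\end{proposition}

\begin{proof}
In the cone $\{x\ne0\}$ the function $F$ has the form \eqref{perturb}, and in the cone
$\{|x|<\varepsilon\sqrt{|z|}\}$ it coincides with $F_1$. These two open cones cover
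$\R^3\setminus\{o\}$, so \eqref{approx} holds uniformly. The bounds \eqref{F.bounds} follow from
homogeneity and from the inequality $\Phi\ge I$, see \eqref{Phi.int}.

For \eqref{T1.1} we have to show that $F_1/F_0\to1$ as $|x|\to\infty$, uniformly in the region
$|x|\le2\varepsilon\sqrt z$. There the functions $Q$ and $z^{3/4}a$ are bounded away from zero and
infinity and have bounded derivatives in $\vartheta$. In view of \eqref{Phi.int}, Laplace's method applies
uniformly with the large parameter $|x|$, and \eqref{saddle} gives the claim.

Now let $x$ be fixed and $z\to\infty$, and let $t$ be related to $\vartheta$ by \eqref{axis.1}. On the axis
we have $\Phi=\theta\sqrt z$ and $\nabla_x\Phi=I_\rho\omega+MJ\omega=\gamma(t)$. By homogeneity, uniformly
in $\vartheta$,
$$
\Phi(g,\vartheta)=\theta\sqrt z+\ip{\gamma(t)}{x}+O(z^{-1/2})\quad\text{and}\quad
a(g,\vartheta)\sim a((0,z),\vartheta).
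$$
Combining \eqref{axis.1}, \eqref{axis.2} and \eqref{Q0}, we find that
$$
a((0,z),\vartheta)=\frac{1}{(2\pi)^{3/2}}\left(\frac{\beta^3}{2|D|}\right)^{1/2}\frac{|m|^2}{k}
\exp\left\{\int_0^T\eta(\sigma)\,d\sigma\right\}=\varkappa_+z^{-3/4}\frac{dt}{d\vartheta}.
$$
Integration over $\vartheta$ yields \eqref{T1.2} for $F$.

It remains to prove \eqref{F.sum}. By Lemmas \ref{lem:coord} and \ref{lem:grad}, $\partial_zI$ has the
sign of $z$, and $\partial_z^2I(x,0)=12/(kn^3)$. Using also \eqref{I.norm} and homogeneity, we obtain
$$
I(x,z)-I(x,0)\ge c\min\left\{z^2|x|^{-3},|z|^{1/2}\right\}.
$$
Hence, by \eqref{F.bounds}, the terms with $|z|>|x|^{8/5}$ contribute at most
$Ce^{-I(x,0)-c|x|^{1/5}}$. For $|z|\le|x|^{8/5}$ and large $|x|$ we have $F=F_0$. Moreover, uniformly in
such $z$, $B(x,z)\sim B(x,0)$ and
$$
I(x,z)=I(x,0)+\frac{6z^2}{kn^3}+O(|x|^{-1/5}).
$$
The variable $z$ runs over a translate of $\Z$. Consequently, by \eqref{jac0},
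$$
\overline F(x)\sim\frac{\sqrt{12}}{2\pi kn^2}\sqrt{\frac{2\pi kn^3}{12}}\,e^{-I(x,0)},
$$
which is \eqref{F.sum}.
\end{proof}

\section{Proofs of the main results}
We need two classical results; both can also be found in Woess \cite[Section 25]{Woess00}. We state them
in the setting of Theorem~\ref{T3}, which includes the group $\Gamma$ with $\overline{(x,z)}=x$.
The tilt \eqref{tilt} reduces both statements to the case when $\mu$ is a probability measure.

The first is the theorem of Margulis \cite{Margulis66}, combined with the Choquet--Deny theorem. Call a
function $K$ harmonic if $K(h)=\sum_s\mu(s)K(hs)$ for all $h$. Then every positive harmonic function with
$K(o)=1$ has the form
\begin{equation}
\label{margulis}
K(h)=\int_{\partial D}e^{\ip{u}{\bar h}}\nu(du)
\end{equation}
for a probability measure $\nu$, and the minimal ones are exactly the exponentials $e^{\ip{u}{\bar h}}$,
$u\in\partial D$.

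The second is the theorem of Ney and Spitzer \cite{NS66} (for $d=1$, the renewal theorem). Let
$\overline G(x):=\sum_{\bar g=x}G(g)$ be the Green function of the projected walk, and write
$x=n\nabla\varphi(u)$ with $u\in\partial D$ and $n>0$. Then, for every fixed $y$,
\begin{equation}
\label{NS.1}
\frac{\overline G(x-y)}{\overline G(x)}-e^{\ip{u}{y}}\to0,\quad|x|\to\infty.
\end{equation}
If $d=2$ and $u=\gamma(t)$ then, in addition,
\begin{equation}
\label{NS.2}
\overline G(x)\sim\frac{e^{-\ip{u}{x}}}{\sqrt{2\pi kn}},\quad|x|\to\infty.
\end{equation}
(The constant $k$ is usually written as $\ip{m}{\Xi^{-1}m}\det\Xi$, where $\Xi=\varphi''(u)-mm^T$ is the
covariance matrix under $\mu_u$.)

Note also that $G(g)\ge\mu^{*j}(h)G(h^{-1}g)$ for all $j$. Therefore,
\begin{equation}
\label{harnack}
\sup_gK(h,g)<\infty\quad\text{for every }h.
\end{equation}
Hence every sequence $g_j\to\infty$ has a subsequence along which $K(\cdot,g_j)$ converges. As $\mu$ has
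finite support, the limit is harmonic, and so it has the form \eqref{margulis}.

\subsection{Proof of Theorem \ref{T1}}
By Proposition~\ref{prop:F}, it suffices to show that
\begin{equation}
\label{goal}
F(g)/G(g)\to1,\quad g\to\infty.
\end{equation}
Put $\ell:=\log(C_0/F)$, where $C_0$ is so large that $\ell\ge1$ on $\Gamma$. By \eqref{I.norm} and
\eqref{F.bounds}, $\ell(g)$ is of order $1+\|g\|$. Thus, by \eqref{approx},
\begin{equation}
\label{f.bound}
f:=F-F*\mu\quad\text{satisfies}\quad|f|\le CF\ell^{-2}.
\end{equation}
Under \eqref{mass} the function $G$ is summable, and for every bounded function $V$ on $\Gamma$ we have
\begin{equation}
\label{riesz}
V=(V-V*\mu)*G.
\end{equation}
In particular, $F=f*G$. We first show that distant points contribute little to this convolution.

Consider the weights
$$
\widehat\mu_g(s):=\mu(s)\frac{F(gs^{-1})}{F(g)}=\mu(s)e^{\delta_g(s)},\qquad
\delta_g(s):=\ell(g)-\ell(gs^{-1}).
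$$
This is our position-dependent change of measure: away from the axis, $\widehat\mu_g$ is close to the
tilted law $\mu_u$ with $u=\gamma(t+\beta n)$. By \eqref{f.bound}, the total mass $P_g$ of
$\widehat\mu_g$ is $1+O(\ell(g)^{-2})$. In particular, $F(gs^{-1})\le CF(g)$ for all $g$ and all $s$ in the
support of $\mu$. Since $s^{-1}$ is itself a product of elements of the support, iteration gives
$F(g)\le CF(gs^{-1})$. So $\delta_g(s)$ is uniformly bounded. By Jensen's inequality and \eqref{mass},
$$
\sum_s\widehat\mu_g(s)\delta_g(s)=\sum_s\widehat\mu_g(s)\log\frac{\widehat\mu_g(s)}{\mu(s)}
\ge P_g\log\frac{P_g}{\varphi(0)}\ge c
$$
for all $g$ outside a finite set.

For the bounded function $V:=F\ell^{-1/2}$ we have
\begin{align*}
\frac{(V*\mu)(g)-V(g)}{F(g)}
&=\sum_s\widehat\mu_g(s)\left(\ell(g)-\delta_g(s)\right)^{-1/2}-\ell(g)^{-1/2}\\
&=\frac{1}{2\ell(g)^{3/2}}\sum_s\widehat\mu_g(s)\delta_g(s)+O\left(\ell(g)^{-5/2}\right).
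\end{align*}
Therefore there exists a finite set $E$ such that, everywhere on $\Gamma$,
$$
cF\ell^{-3/2}\le V*\mu-V+C\mathbf 1_E.
$$
We convolve this inequality with $G$. By \eqref{riesz}, $(V*\mu-V)*G=-V\le0$, and by \eqref{harnack},
$\mathbf 1_E*G\le CG$. Hence $(F\ell^{-3/2})*G\le CG$. Combining this with \eqref{f.bound} and with
$F=f*G$, we conclude that, for all $L\ge1$ and all $g\in\Gamma$,
\begin{equation}
\label{key}
\Bigg|F(g)-\sum_{h:\,\ell(h)\le L}f(h)G(h^{-1}g)\Bigg|\le\frac{C}{\sqrt L}\,G(g).
\end{equation}
The sum here has finitely many terms.

Summing \eqref{key} over all $g$ with $\bar g=x$, we get
$$
\Bigg|\frac{\overline F(x)}{\overline G(x)}
-\sum_{h:\,\ell(h)\le L}f(h)\frac{\overline G(x-\bar h)}{\overline G(x)}\Bigg|\le\frac{C}{\sqrt L}.
$$
Fix $u\in\partial D$ and let $x$ tend to infinity in the direction of $\nabla\varphi(u)$. By
\eqref{F.sum} and \eqref{NS.2}, the first ratio tends to one. Using \eqref{NS.1} for the other ratios,
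we obtain
\begin{equation}
\label{flux}
\Bigg|1-\sum_{h:\,\ell(h)\le L}f(h)e^{\ip{u}{\bar h}}\Bigg|\le\frac{C}{\sqrt L}
\quad\text{for every }u\in\partial D.
\end{equation}

Now take a sequence $g_j\to\infty$ along which $K(\cdot,g_j)$ converges to a function $K$. Integrating
\eqref{flux} with respect to the measure $\nu$ from \eqref{margulis}, we see that \eqref{flux} remains
true with $K(h)$ in place of $e^{\ip{u}{\bar h}}$. Dividing \eqref{key} by $G(g_j)$, we then get
$$
\limsup_{j\to\infty}\left|\frac{F(g_j)}{G(g_j)}-1\right|\le\frac{2C}{\sqrt L}.
$$
Here $L$ is arbitrary, and every sequence tending to infinity has a subsequence of this kind.
This proves \eqref{goal} and the theorem.

\subsection{Proof of Theorem \ref{T2}}
For $g=(x,z)$ and $\sigma\in[0,1]$ put
$$
g_\sigma:=\left(x-\sigma y,\ z-\sigma\zeta+\tfrac{\sigma}{2}\,x\wedge y\right),
$$
so that $g_0=g$ and $g_1=h^{-1}g$. If $x$ is fixed then $g_1=(x-y,z+O(1))$, and \eqref{T2.2} follows
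from \eqref{T1.2}.

Now let $|x|\to\infty$. By \eqref{grad} and \eqref{chord},
$$
\frac{d}{d\sigma}I(g_\sigma)=-\ip{\gamma_0}{y}-\beta\zeta,
$$
where $\gamma_0$ and $\beta$ are evaluated at $g_\sigma$. Consider the three functions $\gamma_0$,
$\|g\|\beta$ and $\|g\|^{3/2}|x|^{1/2}B$. They have degree zero, and so they depend only on the triple
$$
\left(\frac{x}{|x|},\frac{|x|}{\|g\|},\frac{z}{\|g\|^2}\right).
$$
By Lemmas \ref{lem:coord} and \ref{lem:axis}, they extend continuously to the compact closure of the set of
such triples, and the third function is positive there. Along the path $g_\sigma$ the triple changes by
$o(1)$, while $|x|$ and $\|g\|$ change by factors $1+o(1)$, uniformly in $z$. Consequently,
$$
I(g)-I(h^{-1}g)=\ip{\gamma(t)}{y}+o(1)\quad\text{and}\quad B(h^{-1}g)\sim B(g).
$$
Thus \eqref{T2.1} follows from \eqref{T1.1}.

Passing to subsequences, we infer from \eqref{T2.1} and \eqref{T2.2} that every boundary point is one
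of the functions listed in the theorem. All of them occur: the exponential with parameter $u$ is
obtained by keeping $z$ bounded and sending $x$ to infinity in the direction of $\nabla\varphi(u)$.
The function $K_x$ is a mixture of exponentials with a non-atomic measure, and hence it is not minimal.

Let $x'$ tend to infinity in the direction of $\nabla\varphi(u)$. Then the probability measure
$e^{\ip{\gamma(\sigma)}{x'}}d\sigma/H(x')$ concentrates at the point where $\gamma(\sigma)=u$. Therefore,
\begin{equation}
\label{H.ratio}
H(x'+y)/H(x')\to e^{\ip{u}{y}}\quad\text{for every }y.
\end{equation}
If $K_x=K_{\tilde x}$ then $H(\cdot-x)/H(\cdot-\tilde x)$ is constant on $\Z^2$. By \eqref{H.ratio},
$\ip{u}{\tilde x-x}$ is then constant on $\partial D$, and so $x=\tilde x$. Relation \eqref{H.ratio} also
shows that $K_x$ converges to the exponential with parameter $u$ when $x$ tends to infinity in the
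direction of $-\nabla\varphi(u)$. We thus have a continuous bijection from the compactification of $\Z^2$ by
directions onto the Martin boundary. By compactness, it is a homeomorphism.

\subsection{Proof of Theorem \ref{T3}}
Assume first that $[\Lambda,\Lambda]$ is finite. Then the kernel $\Lambda_0$ of the projection is finite.
Let $g_j\to\infty$ and $K(\cdot,g_j)\to K$. We have $|\bar g_j|\to\infty$, and by \eqref{margulis} the
function $K$ is constant on the cosets of $\Lambda_0$. Hence
$$
\frac{\overline G(\bar g_j-\bar h)}{\overline G(\bar g_j)}
=\frac{\sum_{b\in\Lambda_0}K(hb,g_j)}{\sum_{b\in\Lambda_0}K(b,g_j)}\to K(h).
$$
By \eqref{NS.1}, $K$ is an exponential, and so it is minimal.

Assume now that $[\Lambda,\Lambda]$ is infinite. We claim that it contains an element of infinite order
which is central in $\Lambda$. Let $\Lambda_i$, $i\ge2$, be the last infinite term of the lower central
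series. Being finitely generated and nilpotent, it contains an element $q$ of infinite order. Replacing $q$
by a power, we may assume that $q$ commutes with the finite normal subgroup $\Lambda_{i+1}$. For every
$g\in\Lambda$ we have $gqg^{-1}=qb$ with $b\in\Lambda_{i+1}$. It follows that
$q_*:=q^{|\Lambda_{i+1}|}$ is central, as claimed.

Put $g_j:=q_*^j$ for $j\ge1$. Since $g_j$ is central, the set of words $(s_1,\ldots,s_n)$ with product
$g_j$ is invariant under cyclic shifts, and so is the weight $\mu(s_1)\cdots\mu(s_n)$. Every such word
satisfies $\bar s_1+\ldots+\bar s_n=0$. Hence the weighted sum of $\bar s_1$ over these words is zero.
Summing over $n$ and dividing by $G(g_j)$, we obtain
$$
\sum_s\mu(s)K(s,g_j)\,\bar s=0.
$$
The same identity holds for every limit point $K$ of the sequence $K(\cdot,g_j)$. If $K$ were minimal, it
would be an exponential with a parameter $u\in\partial D$, and the identity would read $\nabla\varphi(u)=0$.
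By convexity we would have $\min\varphi=\varphi(u)=1$, contrary to \eqref{cond}. Thus the boundary contains a
non-minimal point.

\end{document}
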